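\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newcommand{\para}[1]{\vspace{3mm}\noindent{\bf #1}\ }
\newcommand{\remark}{\noindent{\bf Remark: }}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\bf {\Large ISOMORPHISM AND MORITA EQUIVALENCE}\\[4mm]
{\large OF THE MINIMAL PRIMITIVE QUOTIENTS OF $U_q(g)$}}\\[1.2cm]
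{\bf ABSTRACT}
\end{center}
\begin{quote}
The quotients of a quantized enveloping algebra $U_q(g)$ by its minimal
primitive ideals form a family of algebras labelled by the central
character. We classify them up to isomorphism and up to Morita equivalence,
for every simple Lie algebra $g$, every $0<q<1$ and every central character,
singular and non-integral ones included. The module category determines $g$
and $q$. Two members of the family are isomorphic exactly when their
parameters are related by a symmetry of the root system and by sign changes.
They are Morita equivalent exactly when the parameters are related by these
operations and a translation within a facet.
\end{quote}
\vspace{5mm}

\para{1.}
Every irreducible representation of a simple Lie algebra $g$ factors through
a quotient of $U(g)$ by a minimal primitive ideal. It is a basic question how
much of the central character such a quotient remembers. For $g=sl_2$ the
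quotients were classified up to isomorphism by Dixmier \cite{Dix} and up to
Morita equivalence by Hodges \cite{Hod}.

The same two problems arise for $U_q(g)$. For $U_q(sl_2)$ the isomorphism
problem was solved by Bavula and Jordan \cite{BJ}, see also \cite{RS}. These
works present the quotients as generalized Weyl algebras, which is special to
rank one, and we know of no solution of either problem in higher rank. Here
we solve both for all $g$. The main tool is the decomposition of the adjoint
action into finite dimensional modules. It supplies a finite set of
valuations, and these force every Morita equivalence to respect the Cartan
subalgebra.

\para{2.}
Let $g$ be a complex simple Lie algebra with root system $R$, positive roots
$R^+$, simple roots $\al_1,\dots,\al_n$, fundamental weights $\om_i$, root
lattice $Q$, weight lattice $P$ and Weyl group $W$. Short roots have
$(\al,\al)=2$. We write $\la_i=(\la,\al_i^\vee)$ and $\rho=\sum\om_i$. Fix a
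real number $0<q<1$ and put $q_\al=q^{(\al,\al)/2}$, $q_i=q_{\al_i}$.

By $U=U_q(g)$ we mean the simply connected form. It is the complex algebra
generated by $E_i,F_i$ and $K_\la$ $(\la\in P)$, with $K_0=1$,
$K_\la K_\mu=K_{\la+\mu}$, the quantum Serre relations, and
\[
K_\la E_iK_{-\la}=q_i^{\la_i}E_i,\qquad
K_\la F_iK_{-\la}=q_i^{-\la_i}F_i,\qquad
[E_i,F_j]=\delta_{ij}\,\frac{K_i-K_i^{-1}}{q_i-q_i^{-1}},
\]
where $K_i=K_{\al_i}$. It has the triangular decomposition $U=U^-U^0U^+$.
With the Hopf structure of \cite{Jan96}, the adjoint action on any
$U$-bimodule is given by $\ad(K_\la)y=K_\la yK_{-\la}$ and
\begin{equation}\label{adj}
\ad(E_i)y=E_iy-K_iyK_i^{-1}E_i,\qquad \ad(F_i)y=(F_iy-yF_i)K_i .
\end{equation}
The subalgebra generated by $E_i$, $F_i$ and $U^0$ is denoted by $U_i$. Its
centre contains the $K_{\om_j}$ with $j\neq i$ and the Casimir element
\begin{equation}\label{cas}
\Omega_i=F_iE_i+\frac{q_iK_i+q_i^{-1}K_i^{-1}}{(q_i-q_i^{-1})^2}.
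\end{equation}
All isomorphisms and Morita equivalences are $\CC$-linear.

\para{3.}
Weights are points of the torus $T=\Hom(P,\CC^\times)$, on which $W$ acts in
the natural way. For $\nu\in P$ we let $q^\nu\in T$ be the character
$\la\mapsto q^{(\la,\nu)}$. A weight module is a module on which $U^0$ acts
diagonalizably.

\begin{definition}
Let $t,t'\in T$.\\
a) A root $\al$ is \underline{integral} for $t$ if $t(\al)=q_\al^{2m}$ for an
integer $m=m_\al(t)$. The set of integral roots is $R_t$, and
$R_t^+=R_t\cap R^+$.\\
b) $t$ is \underline{dominant} if $m_\al(t)\geq0$ for all $\al\in R^+_t$.\\
c) $t$ and $t'$ lie in the \underline{same facet} if
$t'(\al)/t(\al)\in q_\al^{2\ZZ}$ for all $\al\in R$, and for each
$\al\in R_t=R_{t'}$ the integers $m_\al(t)$, $m_\al(t')$ are both positive,
both zero or both negative.
\end{definition}

For $\al\in R_t$ one has $s_\al t=t\,q^{-2m_\al(t)\al}$. Hence $R_t$ is a
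root system. We denote its Weyl group by $W_t$. There is a unique vector
$\la_t$ in the real span of $R_t$ with $(\la_t,\al^\vee)=m_\al(t)$ for all
$\al\in R_t$, and $\la_{wt}=w\la_t$. In particular the $W_t$-orbit of $t$
contains a dominant point.

Let $Z\subset T$ be the finite group of characters trivial on $Q$. A
character $a\in T$ satisfies $a(\al_i)\in q_i^{2\ZZ}$ for all $i$ if and only
if $a\in Z\,q^{2P}$, and then $a(\al)\in q_\al^{2\ZZ}$ for all roots $\al$.

\para{4.}
For $x\in T$ let $M(x)$ be the Verma module of highest weight $xq^{-\rho}$,
and let $L(x)$ be its simple quotient. By the quantum Harish-Chandra theorem
\cite{Jos,VY}, every character of the centre of $U$ occurs on some $M(x)$,
and $M(x)$, $M(y)$ have the same central character if and only if
$y^2\in Wx^2$.

\begin{definition}
For $t=x^2\in T$ let $\fm_t$ be the kernel of the central character of
$M(x)$. The \underline{minimal primitive quotient} with parameter $t$ is
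$A_t=A_t(g,q)=U/U\fm_t$.
\end{definition}

The name is justified by the fact, recalled in paragraph 6, that $U\fm_t$ is
the annihilator of $M(x)$. We will prove the following.

\begin{theorem}
Let $A=A_t(g,q)$ and $A'=A_{t'}(g',q')$, where $g,g'$ are simple with root
systems $R,R'$, and $0<q,q'<1$.\\
a) $A$ and $A'$ are isomorphic if and only if $q=q'$ and there is an
isomorphism of root systems $\gamma:R\to R'$ with $t'(\gamma\al)=t(\al)$ for
all $\al\in R$.\\
b) $A$ and $A'$ are Morita equivalent if and only if $q=q'$ and there is an
isomorphism of root systems $\gamma:R\to R'$ such that $t$ and
$t'\circ\gamma$ lie in the same facet.
\end{theorem}

\para{5.}
We use the following known results. Those on the adjoint action are due to
Joseph and Letzter \cite{JL92,JL94,JL95}. General references are
\cite{Jan96,Jos} and, for real $q$ and arbitrary weights in $T$, \cite{VY}.
The letter $V$ always denotes a simple finite dimensional module with weights
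in $q^P$, and $V[\mu]$ is its subspace of weight $q^\mu$.

\begin{itemize}
\item[(F1)] $U$ is noetherian and $U^-$ is a domain. Lusztig's automorphisms
$T_w$ satisfy $T_w(K_\la)=K_{w\la}$ and fix the centre pointwise. In a weight
module, a vector killed by a power of each $E_i$ and each $F_i$ generates a
finite dimensional submodule.

\item[(F2)] The elements of $U$ which generate a finite dimensional
$\ad(U)$-module form the subalgebra $\cF=\bigoplus_\mu\ad(U)K_{-2\mu}$, where
$\mu$ runs over the dominant elements of $P$.

\item[(F3)] The algebra $\cF_t=\cF/\cF\fm_t$ contains each $V$ with
multiplicity $\dim V[0]$. It acts faithfully on $M(x)$ whenever $x^2\in Wt$.

\item[(F4)] Let $\cO$ be the category of finitely generated weight modules on
which $U^+$ acts locally finitely. Its objects have finite length, and it has
an exact duality $N\mapsto N^\vee$ fixing the simple objects $L(x)$. Each
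$L(x)$ has a projective cover $P(x)$. This has a Verma filtration in which
$M(y)$ occurs $[M(y):L(x)]$ times.

\item[(F5)] $[M(y):L(x)]\neq0$ if and only if $x$ is obtained from $y$ by a
sequence of steps $z\mapsto z\,q^{-m\al}$ with $\al\in R^+_{z^2}$ and
$m=m_\al(z^2)>0$.
\end{itemize}

By (F5), $x^2$ is dominant if and only if $L(x)$ occurs in no Verma module
other than $M(x)$. In that case $M(x)=P(x)$ by (F4). By (F3) we may regard
$\cF_t$ as a subalgebra of $A_t$.

\para{6.}
The algebra $U$ is graded by $P/2P$, with $E_i$, $F_i$, $K_\la$ in the classes
of $0$, $\al_i$, $\la$. We call this grading the parity. The adjoint action
preserves it, so $\cF$ and the centre are even, and $A=A_t$ inherits the
grading. Applying (\ref{adj}) to $K_{-2\om_i}$ shows that
\begin{equation}\label{gens}
E_iK_{-2\om_i}\in\cF,\qquad F_iK_iK_{-2\om_i}\in\cF .
\end{equation}
Since the $K_\la$ normalize $\cF$, every element of $A$ of definite parity
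has the form $fK_\mu$ with $f\in\cF_t$, $\mu\in P$.

Fix $i$, and let $\mathsf l$ and $\mathsf r$ be left and right multiplication
by $F_i$. Induction on $N$ gives
\begin{equation}\label{adN}
\ad(F_i)^Ny=\Bigl(\prod_{k=0}^{N-1}(\mathsf l-q_i^{-2k}\mathsf r)\,y\Bigr)K_i^N .
\end{equation}
For $y=f\in\cF_t$ this vanishes when $N$ is large. Therefore
\begin{equation}\label{rel}
\prod_{k=0}^{N-1}(\mathsf l-q_i^{\mu_i-2k}\mathsf r)\,(fK_\mu)=0 .
\end{equation}
Note that all exponents of $q_i$ here are congruent to $\mu_i$ modulo $2$.

It follows that {\em $A$ acts faithfully on $M=M(x)$} for $x^2\in Wt$.
Suppose that $y$ acts as zero. Write $y=y^++y^-$, collecting the terms
$fK_\mu$ with $\mu_i$ even and with $\mu_i$ odd. In $\End M$ the element
$y^+=-y^-$ is killed by two coprime homogeneous polynomials in
$\mathsf l,\mathsf r$, and hence by a power of $\mathsf l$. As $F_i$ is
injective on $M$, both $y^\pm$ act as zero. Repeating this for each $i$ we
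reduce to $y=fK_\mu$, and (F3) applies.

For modules $M,M'$ let $\cL(M,M')$ be the sum of all submodules of
$\Hom_\CC(M,M')$, under the adjoint action, which are isomorphic to some $V$.
Let $M=M(x)$ with $x^2\in Wt$ dominant. The module $V^*\otimes M(y)$ has a
filtration in which $M(yq^{-\mu})$ occurs $\dim V[\mu]$ times. So the
multiplicity of $V$ in $\cL(M,M)$ is
\[
\dim\Hom_U(V\otimes M,M)=\dim\Hom_U(M,V^*\otimes M)
=[V^*\otimes M:L(x)]=\dim V[0].
\]
Comparing with (F3) we recover the known equality
\begin{equation}\label{kostant}
\cL(M,M)=\cF_t .
\end{equation}
In particular every element of $A$ which is finite under the adjoint action
lies in $\cF_t$.

\para{7.}
We first show that the conditions in the theorem are sufficient. The algebra
$A_t$ depends only on $Wt$, and an isomorphism of Dynkin diagrams induces an
isomorphism of quantized enveloping algebras. Given $z\in Z$, choose
$\zeta\in T$ with $\zeta^2=z$. Then $\zeta(\al_i)=\pm1$, and
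\[
K_\la\mapsto\zeta(\la)K_\la,\qquad E_i\mapsto\zeta(\al_i)E_i,\qquad
F_i\mapsto F_i
\]
is an automorphism of $U$ which pulls $M(x)$ back to $M(\zeta x)$. Thus
$A_t\cong A_{zt}$. This proves sufficiency in a).

For b) we adapt Jantzen's translation principle \cite{Jan79}. We may assume
that $t'=tq^{2\nu}$ with $\nu\in P$, and that $t,t'$ are dominant and lie in
the same facet. Choose $x$ with $x^2=t$, and put $x'=xq^\nu$, $M=M(x)$,
$M'=M(x')$, $\la=\la_t$, $\la'=\la_{t'}$. Then $\la'-\la$ is the orthogonal
projection of $\nu$ to the span of $R_t$. Let $V$ have extremal weight $\nu$.

By (F5), in the Grothendieck group
\[
[L(x')]=\sum_{\kappa\in W_t\la'}a_\kappa\,[M(x'q^{\kappa-\la'})],
\qquad a_\kappa\in\ZZ,\quad a_{\la'}=1 .
\]
Since $t$ is dominant, this gives
\begin{equation}\label{transl}
\dim\Hom_U(V\otimes M,L(x'))=[V^*\otimes L(x'):L(x)]
=\sum_\kappa a_\kappa\dim V[\nu+\kappa-\la'] .
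\end{equation}
Now $\la'-\kappa$ is a non-negative combination of the simple roots of
$R_t^+$, and
\[
|\nu+\kappa-\la'|^2-|\nu|^2=|\kappa-\la|^2-|\la'-\la|^2
=2(\la'-\kappa,\la)\geq0 .
\]
No weight of $V$ is longer than $\nu$. So $\kappa$ contributes only if all
simple roots occurring in $\la'-\kappa$ are orthogonal to $\la$. They are then
orthogonal to $\la'$, whence $|\la'-\kappa|^2=2(\la'-\kappa,\la')=0$. Thus
(\ref{transl}) equals $1$.

The module $V\otimes M$ is projective, so the surjection onto $L(x')$ lifts to
a surjection onto $M'$. This splits because $M'$ is projective. Taking
components of the maps $M'\to V\otimes M\to M'$ in a basis of $V$, we obtain
$p_k\in\cL(M,M')$ and $p_k'\in\cL(M',M)$ with $\sum p_kp'_k=1$. Regard $A_t$
and $A_{t'}$ as algebras of operators on $M$ and $M'$, and put
\[
X=\cL(M,M')\,U^0=U^0\cL(M,M'),\qquad Y=\cL(M',M)\,U^0=U^0\cL(M',M).
\]
These are bimodules over the two algebras. By (\ref{kostant}), $XY$ is an
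ideal of $A_{t'}$, and it contains $1$. By symmetry $YX=A_t$. Hence $A_t$ and
$A_{t'}$ are Morita equivalent.

\para{8.}
For the converse we need valuations on $A=A_t$. The first is the quantum
version of the filtration by highest weights in \cite{Pop}. Choose an
injective homomorphism $h:Q\to\RR$ with all $h(\al_i)>0$. For
$0\neq y\in\cF_t$ let $\deg y$ be the largest value $h(\nu)$ such that $y$ has
a nonzero component in the isotypic subspace of highest weight $\nu$. We claim
that
\begin{equation}\label{deg}
yz\neq0\quad\mbox{and}\quad\deg(yz)=\deg y+\deg z\qquad(y,z\neq0).
\end{equation}

Let first $y,z\in\cF_t$. It suffices to take them isotypic, of highest weights
$\nu$ and $\mu$, and to show that $yz$ has a nonzero component of highest
weight $\nu+\mu$. Passing to the weight components on which $h$ is largest, we
may assume that they are weight vectors. If $a,b$ are maximal with
$\ad(F_i)^ay\neq0$ and $\ad(F_i)^bz\neq0$, then by the $q$-Leibniz rule
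$\ad(F_i)^{a+b}(yz)$ is the product $\ad(F_i)^ay\cdot\ad(F_i)^bz$ times a
nonzero scalar. Iterating, we find lowest weight vectors $y',z'$ of the two
isotypic subspaces with $y'z'\in\ad(U)(yz)$.

By (\ref{adj}), $y'$ and $z'$ commute with $U^-$. They therefore act on
$M(x)\cong U^-$ as right multiplications, by elements which are nonzero by
(F3). As $U^-$ is a domain, $y'z'\neq0$. It is a lowest weight vector of a
module of highest weight $\nu+\mu$, as required.

Next let $d:P\to\RR$ be the homomorphism with $d(-2\mu)=\deg K_{-2\mu}$ for
dominant $\mu$, and put $\deg(fK_\mu)=\deg f+d(\mu)$. This is well defined by
(\ref{deg}) for $\cF_t$. Since $\ad(K_\mu)$ preserves $\deg$ on $\cF_t$,
(\ref{deg}) holds for all elements of definite parity. For general $y\in A$ we
define $\deg y$ as the maximum over the parity components. To prove
(\ref{deg}) on all of $A$ we must show that the associated $\RR$-graded
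algebra $B$ is a domain.

The algebra $B$ inherits the parity grading, the units $K_\la$ and the
relations (\ref{rel}). A product of nonzero elements of $B$ of definite parity
is nonzero. Let $B_j$ be the sum of the parity components $\mu+2P$ with
$\mu_k$ even for all $k>j$. Then $B_0$ is a domain and $B_n=B$. Suppose that
$B_{i-1}$ is a domain.

By (\ref{rel}) the powers of the regular element $F_i$ form a two-sided Ore
set, as in \cite{Mat}. Let $\hat B=B[F_i^{-1}]$, and define $\hat B_j$ in the
same way as $B_j$. Since $F_i^2$ is even, $\hat B_{i-1}$ is a localization of
$B_{i-1}$ and so is a domain. By (\ref{rel}), conjugation by $F_i$ is
diagonalizable on $\hat B_i$, with eigenvalues $q_i^k$, $k\in\ZZ$, and the
eigenspace of $q_i^k$ lies in $\hat B_{i-1}K_{\om_i}^k$. Thus $\hat B_i$ has a
$\ZZ$-grading without homogeneous zero divisors, and $B_i$ is a domain. This
proves (\ref{deg}).

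In particular $A$ is a noetherian domain. We denote its division ring of
fractions by $D$, and extend $\deg$ to a homomorphism $D^\times\to\RR$.

\para{9.}
By (\ref{rel}), every $0\neq y\in A$ is a finite sum of elements $y_k\in D$
with $F_iy_kF_i^{-1}=q_i^ky_k$.

\begin{definition}
The $i$-th \underline{pole order} $o_i(y)$ is the largest $k$ with
$y_k\neq0$. For $m\in\ZZ$ and $m'\in\RR$ we let $A(m,m')$ be the subspace of
$A$ consisting of $0$ and of all $y$ with $\deg y\leq m'$ and $o_i(y)\leq m$
for every $i$.
\end{definition}

Each $o_i$ extends to a homomorphism $D^\times\to\ZZ$, and
$o_i(K_\la)=\la_i$. We claim that {\em an even element $y\in A$ with
$o_i(y)\leq0$ for all $i$ lies in $\cF_t$.}

Fix $i$. The exponents $k$ occurring in $y$ are even and non-positive, so $y$
is killed by a power of $\ad(F_i)$, by (\ref{adN}). Let $C$ be the algebra of
even elements of $A$ which are finite under $\ad(U_i)$. It contains $\cF_t$
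and the $K_{\pm2\om_j}$, $j\neq i$. Put $G=K_{-2\om_i}$. Then $CG$ is a
two-sided ideal of $C$, and every even element lies in some $CG^{-s}$. The
elements $b=F_iK_iG$ and $b'=E_iG$ lie in $C$ by (\ref{gens}). Since $K_iG$ is
central in $U_i$, equation (\ref{cas}) gives
\[
bb'=F_iE_iK_iG^2
=(\Omega_iK_iG)\,G-\frac{q_i(K_iG)^2+q_i^{-1}G^2}{(q_i-q_i^{-1})^2}.
\]
Here $\Omega_iK_iG\in C$, and $(K_iG)^2$ is a unit of $C$. So $b$ has a right
inverse modulo $CG$.

Suppose that $y\notin C$. Then $y=zG^{-s}$ with $s\geq1$ and
$z\in C\setminus CG$, and
\[
\ad(F_i)y=z'G^{-s-1},\qquad z'=(\ad(F_i)z)\,G+(1-q_i^{-2s})\,zb\in C\setminus CG .
\]
By induction no power of $\ad(F_i)$ kills $y$, a contradiction. Thus $y$ is
finite under every $\ad(U_i)$. It is then finite under $\ad(U)$ by (F1), and
lies in $\cF_t$ by (\ref{kostant}). This proves the claim.

We deduce that
\begin{equation}\label{finite}
\dim A(m,m')<\infty .
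\end{equation}
Indeed, the characters of $P/2P$ act on $A$ by automorphisms which send $F_i$
to $\pm F_i$. They preserve all $o_i$ and $\deg$, so $A(m,m')$ is the sum of
its parity components. In a given parity class choose $\mu$ with all
$\mu_i\in\{m,m+1\}$. By the claim, that component lies in $\cF_tK_\mu$.
Finally, the elements of $\cF_t$ of bounded degree span a finite dimensional
space, by (F3).

Elements of distinct degrees are linearly independent. So (\ref{finite}) has
the following consequence.
\begin{itemize}
\item[$(*)$] Let $u\in D^\times$ and $0\neq y\in A$ satisfy $u^ky\in A$ for
all $k\in\ZZ$. Define $\la\in P$ by $\la_i=o_i(u)$. Then $\deg u=\deg K_\la$.
\end{itemize}
For the elements $u^kyK_{-k\la}\in A$ have constant pole orders, and their
degrees are $\deg y+k(\deg u-\deg K_\la)$.

Let $u$ be a unit of $A$ and take $y=1$. Then all powers of $uK_{-\la}$ lie in
$A(0,0)$. So $uK_{-\la}$ is algebraic over $\CC$, and hence is a scalar. Thus
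{\em the units of $A$ are the nonzero multiples of the $K_\la$.}

\para{10.}
From now on suppose that $A=A_t(g,q)$ and $A'=A_{t'}(g',q')$ are Morita
equivalent, through an invertible $(A',A)$-bimodule $X$. Objects attached to
$A'$ carry a prime. We will show that $X$ is graded by weights. Rigidity
results of this kind are known for quantum tori \cite{BRT,Tik}.

As a right $A$-module $X$ is finitely generated and projective, with
endomorphism ring $A'$. Let $\varphi:X\to A$ be a nonzero $A$-linear map. If
$\varphi(y)=0$ with $y\neq0$, then $z\mapsto y\varphi(z)$ is a nonzero element
of square zero in the domain $A'$. So $\varphi$ is injective, and we may assume
that
\[
X\subset A,\qquad A'=\{a\in D\mid aX\subset X\}.
\]

Define a homomorphism $\tau:P'\to P$ by $(\tau\mu)_i=o_i(K'_\mu)$. By $(*)$,
the elements $K'_\mu$ and $K_{\tau\mu}$ also have the same degree. Hence the
commuting operators
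\begin{equation}\label{theta}
y\mapsto K'_\mu\,y\,K_{-\tau\mu}\qquad(\mu\in P')
\end{equation}
preserve the finite dimensional spaces $X\cap A(m,m')$. They act locally
finitely on $X$ and have a common eigenvector $y_0$. We replace $X$ by
$y_0^{-1}X\subset D$ and $A'$ by $y_0^{-1}A'y_0$. Then
\begin{equation}\label{cartan}
K'_\mu=c(\mu)\,K_{\tau\mu}
\end{equation}
for a character $c$ of $P'$. We now have $A\subset X$ and $y_0X\subset A$.
Hence $Ay_0\subset A'$, and $D$ is also the division ring of fractions of
$A'$. By (\ref{cartan}), $\tau$ is injective. Exchanging the roles of $A$ and
$A'$ we see that the ranks agree, so $\tau P'$ has finite index in $P$.

Call $y\in D$ a weight vector of weight $\beta\in Q$ if
$K_\la yK_{-\la}=q^{(\la,\beta)}y$ for all $\la\in P$. Let $S\subset D$ be a
finite dimensional subspace stable under conjugation by the $K_\la$,
$\la\in\tau P'$. The right ideal $\{a\in A\mid Sa\subset A\}$ is nonzero and
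stable under these conjugations. As $\tau P'$ separates the weights, it
contains a weight vector $a\neq0$. Thus $S\subset Aa^{-1}$, and $S$ is spanned
by weight vectors. Since (\ref{theta}) is locally finite, $X$ is spanned by
weight vectors. The same then holds for the inverse bimodule
$\{a\in D\mid aX\subset A\}$.

Consequently $K_\la X=XK_\la=X$ for every $\la\in P$, so $K_\la$ is a unit of
$A'$. By the last statement of paragraph 9, $\tau$ is surjective. We have also
seen that the eigencharacters of the $K_\la$, acting on $D$ by conjugation,
are exactly the $q^\beta$ with $\beta\in Q$. The same applies to $A'$.
Comparing the values of these characters gives $q^\ZZ=q'^{\,\ZZ}$, that is,
$q=q'$. Comparing the characters themselves gives an isomorphism
$\sigma:Q'\to Q$ with
\begin{equation}\label{pairing}
(\tau\mu,\sigma\beta)=(\mu,\beta)\qquad(\mu\in P',\ \beta\in Q').
\end{equation}

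\para{11.}
We identify $P'$ with $P$ through $\tau$, and $Q'$ with $Q$ through $\sigma$.
Then $R$ and $R'$ are two root systems in $Q$, and we will show that they
coincide.

The equivalence $\Phi=X\otimes_A-$ and its inverse take weight modules to
weight modules. Let $X$ be generated over $A$ by vectors of weights
$\beta_1,\dots,\beta_s$. Then every weight of $\Phi N$, with respect to the
$K'_\la$, has the form
\begin{equation}\label{shift}
c\,y\,q^{\beta_k},\qquad y\mbox{ a weight of }N .
\end{equation}
For a finitely generated weight module $N$ let $\cC(N)$ be the set of all
$\xi\in\Hom(Q,\RR)$ which, for each $y\in T$, are bounded above on
$\{\beta\in Q\mid yq^\beta\mbox{ is a weight of }N\}$. By (\ref{shift}) and
its counterpart for $\Phi^{-1}$,
\begin{equation}\label{cone}
\cC(\Phi N)=\cC(N).
\end{equation}

For a Verma module, $\cC$ is the closed dominant Weyl chamber. Suppose that
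$\cC(N)$ contains an interior point of this chamber. Then $U^+$ acts locally
finitely on $N$, so $N=U^-N_0$ with $\dim N_0<\infty$, and $\cC(N)$ contains
the whole closed chamber. Twisting by the $T_w$, we find that every closed
chamber is of the form $\cC(N)$, and that $\cC(N)$ contains each closed
chamber whose interior it meets.

By (\ref{cone}), every closed chamber of $R'$ therefore contains a closed
chamber of $R$, and conversely. So the two systems have the same chambers. The
roots are the primitive vectors of $Q$ on the edges of the cones dual to the
chambers. Hence $\sigma R'=R$.

A linear bijection between irreducible root systems preserves root strings.
With our normalization it is thus an isometry, and $\tau=\sigma$ by
(\ref{pairing}). After composing with a relabelling of the Dynkin diagram and
with some $T_w$, we may assume that
\[
g'=g,\qquad\tau=\sigma=\mathrm{id}.
\]
This changes $t'$ only by an isomorphism of root systems.

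Let $\cO_t$ be the category of $A$-modules which lie in $\cO$. By
(\ref{cone}), $\Phi$ restricts to an equivalence $\cO_t\to\cO_{t'}$. So there
is a bijection $x\mapsto x'$ from $\{x\mid x^2\in Wt\}$ to
$\{x'\mid x'^{\,2}\in Wt'\}$ with $\Phi L(x)\cong L(x')$. By (\ref{shift}),
\begin{equation}\label{coset}
x'\in c\,x\,q^Q .
\end{equation}

\para{12.}
We next compare this bijection with the reflection $s_i=s_{\al_i}$. Fix $i$,
and let $H_i$ be the group generated by the $K_{\om_j}$, $j\neq i$. If $v$ is
the highest weight vector of $L(x)$, then $L(x)^{\rm top}=U_iv$ is a simple
$U_i$-module and is a full eigenspace of $H_i$. On it $\Omega_i$ acts by
$(x(\al_i)+x(\al_i)^{-1})/(q_i-q_i^{-1})^2$.

The space $L(x)^{\rm top}$ is finite dimensional if and only if
$\al_i\in R_{x^2}$ and $m_{\al_i}(x^2)>0$. In that case $L(x)$ is locally
finite under $U_i$, so $\cC(L(x))$ is stable under $s_i$. Otherwise
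$\xi(\al_i)\geq0$ on $\cC(L(x))$. So (\ref{cone}) shows that
\begin{equation}\label{pos}
x^2(\al_i)\in\{q_i^2,q_i^4,\dots\}\iff x'^{\,2}(\al_i)\in\{q_i^2,q_i^4,\dots\}.
\end{equation}

\begin{definition}
$L(y)$ is \underline{weakly contained} in $L(x)$ if it is a quotient of a
submodule $N$ of a direct product of copies of $L(x)$, where $H_i$ acts
diagonalizably on $N$. We write $[x]_i$ for the set of all $y$ such that
$L(x)$ and $L(y)$ are weakly contained in each other.
\end{definition}

The functors $\Phi^{\pm1}$ preserve products, submodules and quotients. They
preserve diagonalizability of $H_i$, because the bimodules are spanned by
weight vectors. Hence our bijection maps $[x]_i$ onto $[x']_i$. Define
$\epsilon\in T$ by $\epsilon(\la)=(-1)^{\la_i}$. We claim that
\begin{equation}\label{classes}
\begin{array}{ll}
[x]_i=\{x,\ \epsilon x,\ s_ix,\ \epsilon\,s_ix\}\mbox{ has four elements}
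&\mbox{if }\al_i\notin R_{x^2},\\[1mm]
{[x]_i}\mbox{ has at most two elements}&\mbox{if }\al_i\in R_{x^2}.
\end{array}
\end{equation}

Let $y\in[x]_i$. The character of $H_i$ on the top of each of the two modules
occurs in the other module, so the two top characters agree. In the notation
of the definition, the corresponding eigenspace of $N$ lies in a product of
copies of $L(x)^{\rm top}$ and maps onto $L(y)^{\rm top}$. By symmetry the two
tops have the same annihilator in $U_i$. In particular $y(\om_j)=x(\om_j)$ for
$j\neq i$, and $y(\al_i)=x(\al_i)^{\pm1}$. This means that $y$ is one of the
four listed points.

These points are distinct unless $x^2(\al_i)=1$, in which case there are only
two of them. If $\al_i$ is integral and $m_{\al_i}(x^2)\neq0$, exactly two of
them have a finite dimensional top. This property is detected by the
annihilator, so the second line of (\ref{classes}) follows.

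Now let $\al_i\notin R_{x^2}$, and let $y$ be one of the four points. Let $J$
be the ideal of $U_i$ generated by $\Omega_i$ and the elements of $H_i$, each
minus its eigenvalue on $L(x)^{\rm top}$. The algebra $U_i/J$ is spanned by
the elements $E_i^aK_{\om_i}^k$ and $F_i^aK_{\om_i}^k$. It therefore acts
faithfully on the infinite dimensional simple module $L(x)^{\rm top}$. Let
$\mathbf v$ be the element of a product of copies of $L(x)$ whose components
run through a basis of $L(x)^{\rm top}$. Then $U_i\mathbf v\cong U_i/J$, and
this space is killed by all $E_j$, $j\neq i$. So $H_i$ acts diagonalizably on
$N=U\mathbf v=U^-U_i\mathbf v$, with $U_i\mathbf v$ as a full eigenspace.

The annihilator $I\subset U_i$ of the highest weight vector of $L(y)$ is a
proper left ideal containing $J$. The submodule $UI\mathbf v=U^-I\mathbf v$
meets $U_i\mathbf v$ in $I\mathbf v$. Hence $N/UI\mathbf v$ is a nonzero
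quotient of $M(y)$, and it maps onto $L(y)$. The same holds with $x$ and $y$
exchanged. This proves (\ref{classes}).

It follows that $\al_i$ is integral for $x^2$ if and only if it is integral
for $x'^{\,2}$. Suppose that it is not. By (\ref{classes}), the square of
$(s_ix)'$ is $x'^{\,2}$ or $s_i(x'^{\,2})$. In the first case (\ref{coset})
gives $s_i(x^2)/x^2\in q^{2Q}$. Evaluating at $\om_i$ we get
$x^2(\al_i)\in q_i^{2\ZZ}$, a contradiction. Thus
\begin{equation}\label{equiv}
\bigl((s_ix)'\bigr)^2=s_i(x'^{\,2})\qquad\mbox{if }\al_i\notin R_{x^2}.
\end{equation}
Together with (\ref{coset}) this gives $s_i(c^2)/c^2\in q^{2Q}$, and evaluating
at $\om_i$ gives $c^2(\al_i)\in q_i^{2\ZZ}$. If instead $\al_i$ is integral
for $x^2$ and $x'^{\,2}$, the same conclusion follows directly from
(\ref{coset}). As $i$ was arbitrary,
\begin{equation}\label{csquare}
c^2=z\,q^{2\nu},\qquad z\in Z,\quad\nu\in P .
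\end{equation}
In particular $x'^{\,2}/x^2\in Zq^{2P}$ and $R_{x^2}=R_{x'^{\,2}}$ for all $x$.

\para{13.}
It remains to compare the signs of the integers $m_\al$. First let $\al$ be a
simple root of the positive system $R^+_{x^2}$. We show by induction on the
height of $\al$, for all $x$ simultaneously, that
\begin{equation}\label{signs}
m_\al(x^2)>0\iff m_\al(x'^{\,2})>0 .
\end{equation}
If $\al$ is simple in $R^+$, this is (\ref{pos}). Otherwise choose $i$ with
$(\al,\al_i)>0$. If $\al_i$ were integral, it would be a second simple root of
$R^+_{x^2}$, which would force $(\al,\al_i)\leq0$. So $\al_i$ is not integral,
and $s_i$ maps $R^+_{x^2}$ onto $R^+_{(s_ix)^2}$. We apply the induction
hypothesis to $s_ix$ and $s_i\al$, and use (\ref{equiv}).

Secondly, dominance can be recognized inside the category. Let $r=|R^+|$. A
Verma module has Gelfand--Kirillov dimension $r$. Its proper quotients have
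smaller dimension, since every nonzero submodule contains a free
$U^-$-module. We claim that $x^2$ is dominant if and only if the following
holds.
\begin{itemize}
\item[$(**)$] If $N\in\cO_t$ has a unique maximal submodule, with quotient
$L(x)$, then all proper quotients of $N$ have Gelfand--Kirillov dimension less
than $r$.
\end{itemize}
If $x^2$ is dominant, such an $N$ is a quotient of $P(x)=M(x)$, and $(**)$
holds. If not, then $L(x)$ occurs in some $M(y)$ with $y\neq x$. So there is a
nonzero map $P(x)\to M(y)^\vee$, and its image contains the socle $L(y)$. Let
$N$ be the image of $P(x)$ in $M(x)\oplus M(y)^\vee$. The centre acts by
scalars on $M(y)^\vee$, whose endomorphism ring is $\CC$, so $N\in\cO_t$. The
surjection $N\to M(x)$ is not injective, because $L(y)$ does not occur in
$M(x)$. So $(**)$ fails.

The Gelfand--Kirillov dimension of a finitely generated module is a Morita
invariant. Hence $x^2$ is dominant if and only if $x'^{\,2}$ is.

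Now choose $x$ with $x^2\in Wt$ dominant. Then $\la_{x^2}$ and
$\la_{x'^{\,2}}$ are dominant for the same positive system $R^+_{x^2}$. By
(\ref{signs}) they vanish on the same simple coroots, so they have the same
sign on every coroot of $R_{x^2}$. Thus $x^2\in Wt$ and $x'^{\,2}\in Wt'$ lie
in the same facet. This proves part b) of the theorem.

Finally let $A'\cong A$. We identify the two algebras and take $X=A$. By the
description of the units, (\ref{cartan}) holds with $y_0=1$. The functor
$\Phi$ then leaves the underlying vector spaces unchanged, so $x'=cx$ and
$Wt'=c^2\cdot Wt$. The average of $\log|y|\in\Hom(P,\RR)$ over a $W$-orbit in
$T$ is $W$-invariant, and hence zero. Therefore $\log|c^2|=0$, and $\nu=0$ in
(\ref{csquare}). Thus $t'\in z\cdot Wt$, which proves part a).

\para{14.}
We record some consequences.
\begin{enumerate}
\item For $g=sl_2$ the algebras $A_t$ and $A_{t'}$ are isomorphic if and only
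if $t'(\al)=t(\al)^{\pm1}$, in agreement with \cite{BJ}. They are Morita
equivalent if and only if $t'(\al)\in t(\al)^{\pm1}q^{2\ZZ}$ and either both
or neither of $t(\al)$, $t'(\al)$ equal $1$.

\item The module category of a single minimal primitive quotient determines
$g$ and $q$. For example, it distinguishes type $B_n$ from type $C_n$ for
$n\geq3$.

\item For $R_t=R$ the Morita classes correspond bijectively to the subsets of
the Dynkin diagram modulo diagram automorphisms. The subset attached to a
dominant $t$ is $\{i\mid t(\al_i)=1\}$.

\item The Morita class is not determined by the conjugacy class of the
singular roots. For $sl_4$ the subsets $\{1\}$ and $\{2\}$ give inequivalent
algebras, although $\al_1$ and $\al_2$ are conjugate under $W$.

\item By paragraph 10, every Morita equivalence between minimal primitive
quotients takes weight modules to weight modules.
\end{enumerate}

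\remark For fixed $g$ and $q$ the classification also holds when $q>1$, since
$U_q(g)\cong U_{1/q}(g)$. It holds as well for any transcendental $q\in\CC$,
since an automorphism of the field $\CC$ moves such a $q$ into the interval
$(0,1)$. We have not treated roots of unity, the forms of $U_q(g)$ with a
smaller Cartan part, or derived equivalences.

\end{document}
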